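# Closed contact metric manifolds of nonpositive curvature are flat

Claude

*Autonomous unpublished manuscript*

**Abstract.** Blair conjectured that every contact metric manifold, other than a flat three-dimensional one, has a plane of positive sectional curvature. The conjecture is false locally. We prove it for closed manifolds in every dimension. The proof combines a Reeb-invariant pair of Legendrian distributions with a strong maximum principle at the points where they fail to be transverse.

## 1. Introduction

Let $(M^{2n+1},\varphi,\xi,\eta,g)$ be a smooth connected contact metric manifold, and put $h=\frac12\mathcal L_\xi\varphi$. Blair conjectured that $g$ cannot have nonpositive sectional curvature unless $n=1$ and $g$ is flat [2, 3]. Krouglov [8] constructed a local counterexample, so a global hypothesis is needed. The conjecture was known in the following cases.

- Constant curvature: Blair [1] and Olszak [10] for $n\ge2$; see [8] for $n=1$.
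- Closed manifolds of strictly negative curvature, by a theorem of Zeghib [13]; see [3].
- Homogeneous contact metric manifolds: Lotta [9].
- Closed 3-manifolds whose contact plane field is not a sum of two line fields: Krouglov [8]. Perrone [11] extended this result and also treated bicontact metric 3-manifolds.

To my knowledge the closed case was open in every dimension, including dimension three.

**Theorem A.** *A closed contact metric manifold of nonpositive sectional curvature is three-dimensional and flat.*

In higher dimensions we prove a statement that covers both the closed and the homogeneous case.

**Theorem B.** *If $n\ge2$ and the automorphism group of the contact metric structure acts cocompactly on $M$, then $M$ has a plane of positive sectional curvature.*

The main analytic step needs no compactness.

**Theorem C.** *Let $M$ be complete, simply connected and nonpositively curved, and let $X_0$ be a unit vector with $hX_0=-X_0$. Then $M$ contains a totally geodesic Euclidean $\mathbb R^3$, with Euclidean coordinates $(z_1,z_2,s)$, along which*
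$$\xi=\cos 2s\,\partial_{z_1}+\sin 2s\,\partial_{z_2}.$$
*The field $X=-\sin 2s\,\partial_{z_1}+\cos 2s\,\partial_{z_2}$ satisfies $X(0)=X_0$, $hX=-X$ and $\varphi X=\partial_s$. Moreover, the eigenvalue $-1$ of $h$ is simple wherever it occurs.*

**Method.** The Legendrian pair in our proof resembles a construction of Cappelletti-Montano, Carriazo and Martín-Molina [6]. On a non-Sasakian $(\kappa,\mu)$-space they use the motion of $h$ under the Reeb flow, through the tensor $\mathcal L_\xi h\circ h$, to produce a Reeb-invariant structure. When the Boeckx invariant satisfies $|I_M|<1$, this structure is a transverse pair of invariant Legendre foliations. It degenerates when $|I_M|=1$.

Nonpositive curvature can replace the $(\kappa,\mu)$-condition in this picture. It makes $h$ invertible on $\ker\eta$, and it makes the form $-\langle\varphi h\,\cdot,\cdot\rangle$ monotone along the flow. Wojtkowski's cone method [12] then gives an invariant Legendrian pair $E^s,E^u$ (§5). Theorem C shows that the pair degenerates only along copies of the flat three-dimensional $(0,0)$-space, for which $I_M=1$. A monodromy argument excludes these copies when $n\ge2$ (§6). An argument at infinity, in the spirit of Zeghib's, excludes the remaining case (§7).

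Theorem C is analogous to the strong maximum principle of Brendle and Schoen [4], but we prove it by a Carleman estimate.

A metric that is compatible in the sense of [7, 8] becomes a contact metric after a constant rescaling, so Theorem A applies to these metrics too.

## 2. Preliminaries

Our conventions are
$$d\eta(U,V)=2\langle U,\varphi V\rangle,\qquad R(U,V)=[\nabla_U,\nabla_V]-\nabla_{[U,V]},\qquad K(U,V)=\langle R(U,V)V,U\rangle .$$
Put $D=\ker\eta$. We use the following standard facts [2]. The tensor $h$ is symmetric, $h\xi=0$, $h\varphi=-\varphi h$, $\nabla_\xi\varphi=0$, and
$$B:=\nabla\xi=A-\varphi,\qquad\text{where } A:=-\varphi h=A^*.$$
In particular, Reeb orbits are geodesics. On $D$,
$$B=-\varphi(1+h),\qquad B^*=\varphi(1-h),\qquad B^2=(B^*)^2=h^2-1 .$$
The Riccati equation along the orbits is
$$\nabla_\xi B=-B^2-R(\cdot,\xi)\xi. \tag{1}$$
Since $\nabla_\xi B=\nabla_\xi A$ anticommutes with $\varphi$, it gives
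$$K(\xi,U)+K(\xi,\varphi U)=-2\langle (h^2-1)U,U\rangle\qquad(U\in D). \tag{2}$$

**From now on $K\le0$.** By (2), $h^2\ge1$ on $D$. So $D=D_+\oplus D_-$ splits smoothly into the positive and negative spectral subbundles of $h$, which $\varphi$ interchanges. The form $Q(U)=\langle AU,U\rangle$ has signature $(n,n)$ on $D$.

Let $\Phi_t$ be the Reeb flow. For $U\in TM$, the Jacobi field $J(t)=d\Phi_tU$ satisfies $J'=BJ$. Hence
$$\tfrac12(|J|^2)'=Q(J),\qquad Q(J)'=|BJ|^2-K(\xi,J)\ge|BJ|^2. \tag{3}$$

Finally, if $X\in D$ is a unit field, $Y=\varphi X$ and $\omega=\langle\nabla X,Y\rangle$, then
$$d\omega(U,V)=\langle R(U,V)X,Y\rangle+\langle\nabla_VX,\nabla_UY\rangle-\langle\nabla_UX,\nabla_VY\rangle. \tag{4}$$

## 3. Dimension three

Let $M^3$ be closed. Choose a local unit section $X$ of $D_-$, so that $hX=-\lambda X$ with $\lambda\ge1$. The form $\omega$ does not depend on the sign of $X$, so it is globally defined.

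We have $BX=(\lambda-1)Y$ and $BY=(\lambda+1)X$, so (4) gives
$$d\omega(X,Y)=-K(X,Y)+\lambda^2-1 .$$
Differentiating $\langle AX,X\rangle=0$ along $\xi$ and using (1) and (2), we get
$$-2\lambda\,\omega(\xi)=-(\lambda^2-1)-K(\xi,X)\le\lambda^2-1 .$$
Since $d\eta(X,Y)=-2$,
$$d(\eta\wedge\omega)(\xi,X,Y)=-2\omega(\xi)-d\omega(X,Y)\le K(X,Y)-(\lambda^2-1)(1-\lambda^{-1}).$$
By Stokes' theorem, $K(X,Y)\equiv0$ and $\lambda\equiv1$. By (2) the scalar curvature vanishes, so $g$ is flat. Thus Theorem A follows from Theorem B.

## 4. Proof of Theorem C

### 4.1. Set-up

Let $x_0$ be the base point of $X_0$. Near $x_0$, the eigenvalues of $h$ close to $-1$ define a smooth subbundle $L\subset D_-$ with $L_{x_0}=\ker(1+h)$. Let $\mathrm{pr}:G\to M$ be its unit sphere bundle. We work in $\mathrm{pr}^*TM$ with the pulled-back connection.

Let $X$ be the tautological section, and put
$$Y=\varphi X,\quad \omega=\langle\nabla X,Y\rangle,\quad \mathcal E=\operatorname{span}(\xi,X,Y),\quad \mathcal N=\mathcal E^\perp,\quad L'=L\cap\mathcal N .$$
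The superscript $\perp$ denotes projection to $\mathcal N$.

A vector $W\in TM$ has a horizontal lift $\hat W$, characterized by $\nabla_{\hat W}X\perp L$. We omit the hat in expressions such as $\nabla_W$, $Wu$ and $\omega(W)$. Put $\mathcal H=\operatorname{span}(\hat\xi,\hat X,\hat Y)\subset TG$. The form $\omega$ vanishes on vertical vectors.

Write $hX=-(1+u)X-v$ with $u\ge0$ and $v\in L'$. Then
$$\begin{aligned}BX&=uY+\varphi v,& BY&=(2+u)X+v,\\ B^*X&=(2+u)Y+\varphi v,& B^*Y&=uX+v.\end{aligned} \tag{5}$$
Define
$$k=-K(X,Y),\qquad \tau=R(\xi,Y)X,\qquad e=\sqrt{u+k},\qquad \varepsilon=\sqrt u+|\tau| .$$

All $O(\cdot)$ estimates are uniform near $X_0$, and $o(1)$ denotes a quantity tending to $0$ at $X_0$. We use Glaeser's inequality: locally, a smooth function $f\ge0$ satisfies $df=O(\sqrt f)$.

The endomorphism $H=-(1+h)|_L$ is nonnegative and vanishes at $x_0$, so it vanishes there to second order. Also $u^2+|v|^2=|HX|^2\le\|H\|u$. Therefore
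$$u+|v|=o(1)\sqrt u,\qquad du=O(\sqrt u),\qquad \nabla v=0\ \text{ at }X_0. \tag{6}$$

**Lemma 1.**

(a) *For unit $U\in\operatorname{span}(X,Y)$ we have $|K(\xi,U)|\le(4+o(1))u$. The vectors $R(\xi,U)U$ and $R(U,\xi)\xi$ are $O(\sqrt u)$.*

(b) *On $\mathcal E$, the four-tensor $R$ is $O(e^2)$, and the four-tensor $\nabla_WR$ is $O(e)$ for every unit $W$. For unit $U_i\in\mathcal E$, the vector $R(U_1,U_2)U_3$ is $O(e)$. In particular, $\varepsilon=O(e)$.*

*Proof.* By (2), $|K(\xi,U)|\le2(|hX|^2-1)=4u+2u^2+2|v|^2$. The Jacobi operators $R(\cdot,V)V$ are semidefinite, so
$$|R(U,V)V|^2\le C|K(U,V)|$$
for bounded $U,V$. This proves (a).

The sectional curvatures in $\mathcal E$ are nonpositive, and their sum over the three coordinate planes of any orthonormal basis is $O(e^2)$. So each is $O(e^2)$, and hence $R|_{\mathcal E}=O(e^2)$. Apply Glaeser's inequality to sectional curvatures of parallel planes along geodesics, and polarize. This bounds $\nabla_WR$.

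Finally, $R(U,V)V=O(e)$ for $U,V\in\mathcal E$. The last claim follows by polarization and the identity
$$3R(U,V)W=\big(R(U,V)W+R(U,W)V\big)-\big(R(V,U)W+R(V,W)U\big).\qquad\square$$

### 4.2. First-order estimates

**Lemma 2.**

(a) *$\xi u=O(u)$ and $\omega(\xi)=O(u)$.*

(b) *$(\nabla_UV)^\perp=O(\varepsilon)$ for $U,V\in\{\xi,X,Y\}$, and $\omega=O(\varepsilon)$ as a form on $G$.*

(c) *The pair $Z=(Z_1,Z_2)=(Xu+2\omega(Y),\,Yu-2\omega(X))$ satisfies $|Z|\le(2+o(1))\sqrt u\,e$.*

(d) *The brackets of $\hat\xi,\hat X,\hat Y$ lie in $\mathcal H$ up to $O(e)$.*

*Proof.* Put $T(W,U,V)=\langle(\nabla_WB)U,V\rangle$. For $U,V\in\{X,Y\}$ we have $\langle(\nabla_W\varphi)U,V\rangle=0$. Differentiating $\langle AX,Y\rangle=1+u$ and $\langle AX,X\rangle=\langle AY,Y\rangle=0$ therefore gives
$$\begin{aligned}T(W,X,Y)=T(W,Y,X)&=Wu,\\ -T(W,X,X)=T(W,Y,Y)&=2(1+u)\omega(W),\end{aligned} \tag{7}$$
with errors bounded by $C|v|\big(|(\nabla_WX)^\perp|+|(\nabla_WY)^\perp|\big)$. The Ricci identity gives
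$$\langle(\nabla_UB^*)V,W\rangle=T(U,W,V)=T(W,U,V)+\langle R(\xi,V)U,W\rangle. \tag{8}$$

(a) By (1) and Lemma 1, $(\nabla_\xi h)X=O(\sqrt u)$. Differentiate $(1+h)X=-uX-v\in L$ along $\xi$ and project to $D\ominus L$, where $1+h$ is invertible. This gives $\nabla_\xi X=O(\sqrt u)$, and so $\nabla_\xi Y=O(\sqrt u)$. By (1), $T(\xi,U,V)=O(u)$ for $U,V\in\{X,Y\}$. Now (7) gives (a).

(b) Put
$$x=(\nabla_XX)^\perp,\quad y=(\nabla_YY)^\perp,\quad p=(\nabla_XY)^\perp,\quad q=(\nabla_YX)^\perp .$$
Horizontality gives $x,q\perp L'$. Let $\nu\in\mathcal N$ represent $\omega|_{\mathcal N}$. Let $v_U$ be the $L'$-component of $\nabla_Uv$; the remaining components are $O(|v|)$.

Take $U,V\in\{X,Y\}$ and $W\in\mathcal N$ in (8), and compute the left side from (5). Up to errors $O(\sqrt u)$ we obtain
$$\begin{aligned}
&\text{(i)}\quad 2p-B^*x+\varphi v_X=-2\nu, &&\text{(ii)}\quad v_Y-B^*y=2\nu,\\
&\text{(iii)}\quad v_X-B^*p=\tau^\perp, &&\text{(iv)}\quad 2y-B^*q+\varphi v_Y=-\tau^\perp .
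\end{aligned}$$
Evaluating $d(d\eta)=0$ on $X,Y,W$ gives $((\nabla_X\varphi)Y-(\nabla_Y\varphi)X)^\perp=0$, that is,
$$\text{(v)}\quad p-q=\varphi(x+y).$$

We claim that at $X_0$ the homogeneous system (i)–(v), in the unknowns $x,y,p,q,\nu,v_X,v_Y$, has only the zero solution. The system splits along $L'\oplus\varphi L'$ and its orthogonal complement in $\mathcal N$.

- On the complement, $B^*$ is invertible and the $v$-terms are absent. Then (iii) gives $p=0$, (i)+(ii) gives $x+y=0$, (v) gives $q=0$, and (iv) gives $y=0$.
- On $L'\oplus\varphi L'$, we have $B^*=2\varphi$ on $L'$, $B^*=0$ on $\varphi L'$, and $x,q\in\varphi L'$. Then (iii) gives $v_X=0$ and $p\in\varphi L'$, while (iv) gives $2y=-\varphi v_Y$. So (i)+(ii) reads $2p+v_Y=0$, whence $p=v_Y=y=0$. Now (v) gives $q=x=0$.

In both cases $\nu=0$ by (ii). This proves the claim.

Injectivity is an open condition, so near $X_0$ all the unknowns are $O(\varepsilon)$. Together with (5) and the proof of (a), this proves (b), except for the bounds on $\omega(X)$ and $\omega(Y)$. These come next.

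(c) By (7) and (8), up to $O(|v|\varepsilon)$,
$$Xu+2(1+u)\omega(Y)=\langle R(X,Y)\xi,X\rangle,\qquad 2(1+u)\omega(X)-Yu=\langle R(X,Y)\xi,Y\rangle .$$
For unit $U\in\operatorname{span}(X,Y)$, the Cauchy–Schwarz inequality for $R(\cdot,U)U$ gives
$$|\langle R(X,Y)\xi,U\rangle|^2=|\langle R(\varphi U,U)U,\xi\rangle|^2\le k\,|K(\xi,U)|\le(4+o(1))uk .$$
Hence $\omega(X)$ and $\omega(Y)$ are $O(\sqrt u)$, and (c) follows from (6).

(d) Let $U,V\in\{\xi,X,Y\}$. The bracket $[\hat U,\hat V]$ projects to $\nabla_UV-\nabla_VU$, which lies in $\mathcal E$ up to $O(\varepsilon)$. Its vertical part, paired with a local unit section $X'$ of $L'$, is
$$\langle\nabla_{[\hat U,\hat V]}X,X'\rangle=\langle\nabla_UX,\nabla_VX'\rangle-\langle\nabla_VX,\nabla_UX'\rangle-\langle R(U,V)X,X'\rangle .$$
Here $\nabla_UX\in\mathbb R\xi+O(\varepsilon)$ and $\langle\xi,\nabla_VX'\rangle=-\langle BV,X'\rangle=O(|v|)$. So the vertical part is $O(e)$. $\square$

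### 4.3. The pointwise maximum principle

**Lemma 3.** *At $X_0$ we have $k=0$, $\tau=0$ and $XXu=YYu=0$.*

*Proof.* All quantities are evaluated at $X_0$. There (i)–(v) are exact, $v_X=v_Y=0$ by (6), and $\tau\in\mathcal N$ by Lemma 1(a). Put $m=(x+y)/2$. Solving the system gives
$$p=B^*m,\quad q=Bm,\quad y=(h^2+h)m,\quad x=(2-h-h^2)m,$$
$$\tau=-(h^2-1)m,\qquad 2\nu=(h^2-1)\varphi hm .$$
Put $\beta=\langle(h^2-1)m,m\rangle\ge0$. At $X_0$ the form $\omega$ vanishes on $\mathcal H$, so (4) gives
$$\begin{aligned}X\omega(Y)-Y\omega(X)&=k+\langle p,q\rangle-\langle x,y\rangle+\langle\nu,p-q\rangle\\
&=k+\langle(h^2-1)(h^2+3h+1)m,m\rangle\ \ge\ k-\tfrac54\beta .\end{aligned}$$

We next bound $\beta$. We have $R(\xi,X)Y=-\tau$, so the Bianchi identity gives $R(X,Y)\xi=2\tau$. For $c\in\mathbb R$, the nonpositive function $t\mapsto K(\xi+tcY,X+tm)$ vanishes at $t=0$. Its coefficient of $t^2$ is therefore nonpositive:
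$$-c^2k+6c\langle\tau,m\rangle+K(\xi,m)\le0\qquad\text{for all }c .$$
Hence $9\beta^2\le k|K(\xi,m)|\le2k\beta$, by (2). So $\beta\le\frac29k$.

Put $\Delta=XXu+YYu$. Both terms are nonnegative, since $u$ has a minimum. We have shown that
$$XZ_1+YZ_2\ge\Delta+\tfrac{13}9k .$$
On the other hand, Lemma 2(c), applied along the integral curves of $\hat X$ and $\hat Y$, gives $|XZ_1|\le\sqrt{2k\,XXu}$ and $|YZ_2|\le\sqrt{2k\,YYu}$. Thus
$$\Delta+\tfrac{13}9k\le2\sqrt{k\Delta}\le\Delta+k .$$
So $k=0$, then $\Delta=\beta=0$, and finally $\tau=0$. $\square$

### 4.4. Unique continuation

Let $(s_1,s_2)$ be Cartesian and $(r,\vartheta)$ polar coordinates on $\mathbb R^2$.

**Lemma 4.** *Let $N\ge3$. Let $F,f_i,g_{ij}$ be smooth, compactly supported, vector-valued functions on $\mathbb R^2$ with*
$$\partial_iF=f_i+\textstyle\sum_j\partial_jg_{ij}.$$
*If $F$, $rf$ and $g$ lie in $L^2(r^{-N}ds_1ds_2)$, then in that space $\|F\|\le C(\|rf\|+\|g\|)$, with $C$ independent of $N$.*

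*Proof.* Put $t=\log r$. The frames $(r\partial_1,r\partial_2)$ and $(\partial_t,\partial_\vartheta)$ differ by a rotation through $\vartheta$. Therefore
$$(\partial_tF,\partial_\vartheta F)=G_0+\partial_tG_1+\partial_\vartheta G_2,\qquad |G_i|\le C(r|f|+|g|).$$
Multiply by $\exp(-ct)$, where $c=(N-2)/2\ge\frac12$, and take the Fourier transform on $\mathbb R\times S^1$. The two derivatives become multiplication by $c+i\sigma$ and $i\ell$. Divide by $(c^2+\sigma^2+\ell^2)^{1/2}\ge\frac12$ and apply Plancherel's theorem. $\square$

Let $\Psi(s_1,s_2)\in G$ be the image of $X_0$ under the time-one flow of $s_1\hat X+s_2\hat Y$.

**Proposition 5.** *$u\circ\Psi$ vanishes near $0$.*

*Proof.* We pull everything back by $\Psi$. By Lemma 3 and nonnegativity, $u=O(r^4)$ and $k=O(r^2)$. So the order of vanishing $N_0\le\infty$ of the smooth function $u+r^2k$ at $0$ is at least $4$.

For $3\le N<N_0$ and small $\rho>0$ put
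$$\|F\|^2=\int_{r\le\rho}r^{-N}|F|^2\,ds_1ds_2,\qquad a=N\|\sqrt u/r\|,\qquad b=\|e\| .$$
Both $a$ and $b$ are finite. Below, $C$ is independent of $N$ and $\rho$, and $C_\rho$ is independent of $N$.

*Step 1: the surface is almost tangent to $\mathcal H$.* Let $\Theta$ be a vector-valued 1-form on $G$ with kernel $\mathcal H$, and put $w=|\Psi^*\Theta|$. We have $\Theta(\partial_r\Psi)=0$ and $|\partial_\vartheta\Psi|\le Cr$. By Lemma 2(d),
$$|\partial_r\Theta(\partial_\vartheta\Psi)|=|d\Theta(\partial_r\Psi,\partial_\vartheta\Psi)|\le C\big(re+|\Theta(\partial_\vartheta\Psi)|\big).$$
Gronwall's inequality gives $w(r,\vartheta)\le C\int_0^re(r',\vartheta)\,dr'$. Hardy's inequality states that
$$\int_0^\rho r^{-N-1}f^2\,dr\le4N^{-2}\int_0^\rho r^{-N+1}(f')^2\,dr\qquad\text{if }f(0)=0.$$
It yields
$$N\|w/r\|\le Cb. \tag{9}$$

*Step 2: $\tau$ is small in the weighted norm.* Put $\psi_i=\partial_i(\mathrm{pr}\circ\Psi)$. For $V=X,Y$ define a vector-valued 1-form by $\sigma_V(\partial_i)=R(\xi,V)\psi_i$. By Lemma 1,
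$$\sigma_Y=\tau\,ds_1+O(\sqrt u+re+w),\qquad \sigma_X=-\tau\,ds_2+O(\sqrt u+re+w),$$
and the remainders are smooth.

We claim that $d^\nabla\sigma_V=O(e+w)$. The vectors $\psi_i$, $\nabla_i\xi$ and $\nabla_iV$ lie in $\mathcal E$ up to $O(e+w)$. So the terms in which $\xi$ or $V$ is differentiated are $O(e+w)$, by Lemma 1(b). The terms in which $\psi_i$ is differentiated cancel. By the second Bianchi identity, the remaining terms, paired with a unit vector $W$, equal $-\langle(\nabla_WR)(\xi,V)\psi_1,\psi_2\rangle$. This is also $O(e+w)$ by Lemma 1(b), and the claim follows.

In a local frame we therefore have $\partial_i\tau=f_i+\sum_j\partial_jg_{ij}$, with smooth
$$f=O(e+w),\qquad g=O(\sqrt u+re+w).$$
Multiply by a cutoff that equals $1$ for $r\le\rho$ and is supported in $r<2\rho$. Lemma 4 and (9) give
$$\|\varepsilon\|\le C\rho(a+b)+C_\rho\rho^{-N/2}. \tag{10}$$

*Step 3: the Carleman estimate.* Let $\theta^1,\theta^2$ be the pull-backs of $\langle d\,\mathrm{pr},X\rangle$ and $\langle d\,\mathrm{pr},Y\rangle$. Then $\theta^i=ds_i+O(r)$. Let $*$ be the Hodge star of this coframe, and put $\zeta=*du+2\omega$. By Lemma 2,
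$$\zeta=Z_1\theta^2-Z_2\theta^1+O(u+w\varepsilon),$$
and hence
$$|\zeta|\le(2+o(1))\sqrt u\,e+C(u+w\varepsilon). \tag{11}$$

For bounded $U\in\mathcal H$ we have $\nabla_UY=O(\varepsilon)$ and $\nabla_UX\in\mathbb R\xi+O(\varepsilon)$. For bounded $V\in TG$, the quantity $\langle\nabla_VY,\xi\rangle=-\langle \mathrm{pr}_*V,B^*Y\rangle$ is $O(\sqrt u)$, and it is $O(u)$ if $V\in\mathcal H$. Apply (4) to $\partial_r\Psi\in\mathcal H$ and $r^{-1}\partial_\vartheta\Psi$. Using Lemma 1(b) and $k=e^2+O(\varepsilon^2)$, we obtain
$$d\omega(\partial_1,\partial_2)=(1+O(r))e^2+O(\varepsilon^2+ew). \tag{12}$$

Put $\chi=r^{-N}$. Uniformly in $N$,
$$d{*d\chi}=(1+O(r))N^2r^{-N-2}\,ds_1\wedge ds_2 .$$
We integrate the identity
$$u\,d{*d\chi}+2\chi\,d\omega=-d\chi\wedge\zeta+d(u\,{*d\chi}+2\chi\omega)$$
over $r_0\le r\le\rho$.

The outer boundary term is at most $C_\rho N\rho^{-N}$. For the inner one, choose an integer $j$ with $N<j\le N_0$. On the disc,
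$$u=O(r^j),\quad du=O(r^{j-1}),\quad e=O(r^{j/2-1}),\quad w=O(r^{j/2}).$$
By (11), $\omega=O(r^{j-1})$. So the inner boundary term is $O(r_0^{\,j-N})$, which tends to $0$ with $r_0$.

By (9), (11) and (12), we obtain
$$(1-\delta)(a^2+2b^2)\le(2+\delta)ab+C\big(\rho a^2+\rho b^2+b\|\varepsilon\|+\|\varepsilon\|^2\big)+C_\rho N\rho^{-N},$$
where $\delta\to0$ as $\rho\to0$, uniformly in $N$. The form $a^2-2ab+2b^2$ is positive definite. Insert (10) and fix $\rho$ small enough. Then
$$a^2+b^2\le C_\rho N\rho^{-N}\qquad(3\le N<N_0).$$
If $N_0$ were finite, the left side would tend to infinity as $N\uparrow N_0$. So $N_0=\infty$, and
$$\int_{r\le\rho}(\rho/r)^Ne^2\le C_\rho N\qquad\text{for all }N\ge3.$$
Letting $N\to\infty$ gives $e=0$ for $r<\rho$. $\square$

### 4.5. Construction of the flat

Let $\mathcal S$ be the closed set of unit vectors $X$ with $hX=-X$. Lemma 3 and Proposition 5 apply at each of its points. So $e=\varepsilon=0$ on $\mathcal S$. By Lemma 2 and (5), on $\mathcal S$ the only nonzero derivatives $\nabla_UV$ with $U,V\in\{\xi,X,Y\}$ are
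$$\nabla_Y\xi=2X,\qquad\nabla_YX=-2\xi. \tag{13}$$

In particular, on $\mathcal S$ the fields $\hat\xi,\hat X,\hat Y$ agree with the horizontal lifts of $\xi,X,Y$ to the unit sphere bundle of $D$, for the projected connection. These lifts are globally defined and complete. Their flows preserve $\mathcal S$, by Proposition 5 and Lemma 2(a). By Lemma 2(d) and (13), on $\mathcal S$ we have
$$[\hat\xi,\hat X]=0,\qquad[\hat Y,\hat\xi]=2\hat X,\qquad[\hat Y,\hat X]=-2\hat\xi .$$

Starting at $X_0$, flow along $\hat Y$ for time $s$, along $\hat X$ for time $t_2$, and along $\hat\xi$ for time $t_1$. Let $F(t_1,t_2,s)\in M$ be the base point of the result. The bracket relations give
$$\partial_{t_1}F=\xi,\qquad\partial_{t_2}F=X,\qquad\partial_sF=Y+2t_1X-2t_2\xi .$$
Put $z_1=t_1\cos2s-t_2\sin2s$ and $z_2=t_1\sin2s+t_2\cos2s$. The coordinate fields of $(z_1,z_2,s)$ are then
$$\cos2s\,\xi-\sin2s\,X,\qquad \sin2s\,\xi+\cos2s\,X,\qquad Y.$$
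They are orthonormal, and they are parallel by (13). So $F$ is a totally geodesic isometric immersion of $\mathbb R^3$. It is an embedding because $M$ is a Hadamard manifold. We call the planes $s=\text{const}$, and the lines in them, *horizontal*.

It remains to prove simplicity. Suppose that $\ker(1+h)$ at $x_0$ contains a circle $X(\vartheta)$ of unit vectors, and put $c(\vartheta)=\exp_{x_0}(\pi\varphi X(\vartheta))$. In the flat determined by $X(\vartheta)$, the Reeb orbits of $x_0$ and $c(\vartheta)$ are parallel. So the convex function $t\mapsto d(\Phi_tc(\vartheta),\Phi_tc(0))$ is bounded, hence constant. For $U=c'(0)\ne0$ it follows that $|d\Phi_tU|$ is constant. By (3), $BU=0$.

The geodesic tangent to $U$ therefore lies in a horizontal plane of one of our flats, and is everywhere orthogonal to $D_+$. Along $c$, the gradient of $d(x_0,\cdot)$ lies in $D_+$. Extend it from $c$ to a local section $V$ of $D_+$. Then
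$$\operatorname{Hess}d(x_0,\cdot)(U,U)=\langle\nabla_UV,U\rangle=0 .$$
This contradicts the positivity of the second fundamental form of distance spheres. Theorem C is proved. $\square$

## 5. The invariant Legendrian pair

We now prove Theorem B by contradiction. Assume that $n\ge2$, $K\le0$, and the automorphism group is cocompact. Then $M$ is complete. After passing to the universal cover, $M$ is a Hadamard manifold, and its automorphism group is still cocompact. In particular, $h$ is bounded.

To *recenter* at a sequence of points means to move them into a fixed compact set by automorphisms and pass to a convergent subsequence.

Let $\partial M\cong S^{2n}$ be the visual boundary. Let $x^+$ and $x^-$ be the forward and backward endpoints of the Reeb orbit of $x$. They depend continuously on $x$. We use the following standard facts [5, Chapters II.2, II.8, II.9].

- **(H1)** The distance between two geodesics, and the distance to a closed convex set, are convex. Two lines at bounded distance are *parallel*: they bound a flat strip. A line at bounded distance from a complete totally geodesic submanifold is parallel to a line in it.
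- **(H2)** If the ray $c$ ends at $q$ and $p\in\partial M$, then $\angle_{c(t)}(q,p)$ is nondecreasing. It tends to the Tits angle $\angle(q,p)=\angle(p,q)$.
- **(H3)** A triangle with one ideal vertex, whose two other angles are positive and sum to $\pi$, spans a flat half-strip.

Call $x$ *singular* if $h_x$ has the eigenvalue $-1$, and *regular* otherwise. The singular set $S$ is closed. It is flow-invariant by Theorem C.

Let $E^s_x$ be the space of $U\in D_x$ for which $|d\Phi_tU|$ is bounded for $t\ge0$. Define $E^u_x$ in the same way with $t\le0$.

**Lemma 6.**

(a) *$E^s$ and $E^u$ are continuous Legendrian subbundles of $D$. They are transverse at regular points.*

(b) *Every normal parallel Jacobi field $W$ along a Reeb orbit satisfies $h^2W=W$. In particular, a regular orbit is parallel to no other line.*

*Proof.* (a) By (3), $U\in E^s$ if and only if $Q(d\Phi_tU)\le0$ for all $t\ge0$. So $E^s$ is closed in $TM$, and $\dim E^s_x\le n$.

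Choose an $n$-plane in $D_{\Phi_tx}$ on which $Q$ is negative definite, pull it back to $x$, and let $t\to\infty$. By (3), any limit plane lies in $E^s_x$. So $E^s$ has constant rank $n$, and being closed it is continuous.

For Jacobi fields in $E^s$, the quantity $d\eta(J_1,J_2)=\langle J_1',J_2\rangle-\langle J_1,J_2'\rangle$ is constant. It vanishes, because $J_i$ is bounded and $J_i'\in L^2(0,\infty)$ by (3). The same arguments apply to $E^u$.

If $0\ne U\in E^s\cap E^u$, then $|d\Phi_tU|$ is constant. So $BU=0$ by (3), and the point is singular.

(b) For every $J=d\Phi_tU$, the quantity $\langle J',W\rangle=\frac12d\eta(J,(1-h)W)$ is constant. The flow preserves $d\eta$, so $(1-h)W$ is flow-invariant. It is bounded, so (3) gives $B(1-h)W=0$. That is, $h^2W=W$. $\square$

**Lemma 7.** *Every point has a chart $O_1\times O_2\subset\mathbb R^{n+1}\times\mathbb R^n$ and a smaller neighbourhood $O'$ with the following property. For $y\in O'$, the set $\{z\in O_1\times O_2: z^+=y^+\}$ is the graph of a $C^1$ map $f_y:O_1\to O_2$. This graph is tangent to $\mathbb R\xi\oplus E^s$, and $f_y$ depends continuously on $y$ in the $C^1$ topology on compact sets. The same holds for backward endpoints and $E^u$.*

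*Proof.* Choose coordinates such that, at the centre, the first factor is $\mathbb R\xi\oplus E^s$ and $Q$ is positive definite on the second. Let $O_1,O_2$ be balls of the same small radius, and let $O'$ be the product of the balls of half that radius.

If $z\ne z'$ have the same first coordinate, then
$$\tfrac12\tfrac d{dt}\big|_{t=0}\,d(\Phi_tz,\Phi_tz')^2=Q_z(z'-z)+O(|z'-z|^3)>0 .$$
By convexity, $z$ and $z'$ have different forward endpoints. So each fibre of $z\mapsto z^+$ meets each slice $\{\mathrm{pt}\}\times O_2$ at most once.

The distribution $\mathbb R\xi\oplus E^s$ is the graph of a continuous matrix function $P$, and we may assume $\|P\|\le\frac1{10}$. By Peano's theorem, every segment in $O_1$ that starts below $y$ lifts to a curve in $O_1\times O_2$ that starts at $y$ and is tangent to the distribution. The forward flow does not increase the length of this curve, so the forward endpoint is constant along it. Hence the fibre through $y$ is a graph over all of $O_1$.

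Lifting short segments at each point of the graph shows that the directional derivatives of $f_y$ are given by $P$. So $f_y$ is Lipschitz, and therefore $C^1$. Continuity in $y$ follows from the Arzelà–Ascoli theorem and the continuity of $z\mapsto z^+$ and of $P$. $\square$

By cocompactness there is $d_0\in(0,1)$ such that every closed ball of radius $d_0$ lies in a set $O'$, for either time direction. Transverse intersections persist under $C^1$ perturbation. So Lemmas 6 and 7 give the following statement, and its time reversal.

**Lemma 8.** *Suppose that $y_j\to y$ and $z_j\to z$, where $z$ is regular, $y^+=z^+$ and $d(y,z)\le d_0$. Then for large $j$ there are points $\tilde z_j\to z$ with $\tilde z_j^{\,+}=y_j^+$ and $\tilde z_j^{\,-}=z_j^-$.*

## 6. There are no singular points

Suppose that $S\ne\emptyset$. By Theorem C, each $y\in S$ lies in a three-dimensional flat and in a horizontal plane of that flat, namely
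$$F_y=\exp_y\big(\mathbb R\xi\oplus\ker(h^2-1)\big),\qquad \Pi_y=\exp_y(\ker B).$$
Both depend continuously on $y\in S$, and two of these flats are equal or disjoint. Two points of $F_y$ have the same forward endpoint exactly when their heights $s$ differ by a multiple of $\pi$.

Every horizontal line of $F_y$ is parallel to a Reeb orbit in $F_y$. So (H1) and Lemma 6(b) give:

$(\ast)$ *A line parallel to a horizontal line of $F_y$ lies in $F_y$.*

**Lemma 9.** *Let $y\in S$, $z^+=y^+$ and $0<d(z,\Pi_y)<\pi$. Then $d(\Phi_tz,\Pi_y)$ tends to $\infty$ as $t\to-\infty$ and to $0$ as $t\to+\infty$. Moreover, $z$ is regular.*

*Proof.* The hypotheses imply $z\notin F_y$. The function $d(\Phi_tz,\Pi_y)$ is convex and bounded for $t\ge0$, so it is nonincreasing. It is unbounded by (H1) and $(\ast)$.

Suppose its limit at $+\infty$ were positive. Recentering at $\Phi_tz$ as $t\to\infty$, together with the nearest points of $\Pi_y$, would give a pair satisfying the hypotheses for which this function is constant. We have just excluded that.

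Now suppose that $z$ is singular. The function $f=d(\cdot,F_y)$ is convex on the plane $\Pi_z$, and it tends to $0$ along the forward orbit of $z$. Put $c=f(z)/2>0$. Then $\{f\le c\}$ is an unbounded, proper, closed convex subset of $\Pi_z$ with nonempty interior. Its boundary contains a convex arc going to infinity, along which the tangent directions converge.

Recenter at points going to infinity along this arc. In the limit we obtain two of our flats, $F'$ and $F''$, and a horizontal line of $F'$ at constant distance $c$ from $F''$. This line is parallel to a line of $F''$, which lies in $F'$ by $(\ast)$. So $F'=F''$, contradicting $c>0$. $\square$

Let
$$\mathcal K=\{(y,z):\ y\in S,\ \ z^+=y^+,\ \ d(z,y)=d(z,\Pi_y)=d_0\}.$$
This set is closed and invariant under automorphisms.

It is also nonempty. The fibre of the forward endpoint map through $y\in S$ has dimension $n+1\ge3$, so it contains points close to $y$ and outside $\Pi_y$. By Lemma 9, the orbit of such a point passes at distance exactly $d_0$ from $\Pi_y$.

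**Claim.** *There is $\delta>0$ with the following property. If $(y,z)\in\mathcal K$ and $\Pi$ is a horizontal plane of $F_y$ within distance $\delta$ of $\Pi_y$, then there is $(\tilde y,\tilde z)\in\mathcal K$ with $\tilde y\in\Pi$ and $\tilde z^{\,-}=z^-$.*

Suppose not, and take counterexamples $(y_j,z_j,\Pi_j)$ with $d(\Pi_j,\Pi_{y_j})\to0$. After recentering, $(y_j,z_j)\to(y,z)\in\mathcal K$, and there are points of $\Pi_j$ converging to $y$. The point $z$ is regular by Lemma 9.

Lemma 8 gives points $\tilde z_j\to z$ that have the forward endpoint of $\Pi_j$ and the backward endpoint of $z_j$. We have $d(\tilde z_j,\Pi_j)\to d_0$. By Lemma 9 we can move $\tilde z_j$ along its orbit until this distance equals $d_0$. Together with its nearest point in $\Pi_j$, it then forms a pair of the required kind. This contradiction proves the claim.

Start with $(y,z)\in\mathcal K$ and apply the claim finitely many times, raising the height in $F_y$ by a total of $\pi$. We obtain $(\tilde y,\tilde z)\in\mathcal K$ with
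$$d(\Pi_y,\Pi_{\tilde y})=\pi,\qquad \tilde z^{\,-}=z^-,\qquad \tilde z^{\,+}=\tilde y^{\,+}=y^+=z^+ .$$
So the orbits of $z$ and $\tilde z$ are parallel. They are distinct, since one approaches $\Pi_y$ and the other approaches $\Pi_{\tilde y}$. But $z$ is regular, which contradicts Lemma 6(b). Hence $S=\emptyset$.

## 7. The regular case

Now no Reeb orbit is parallel to another line. Let $\Lambda\subset\partial M$ be the set of all forward and backward endpoints of Reeb orbits.

**Step 1.** *Two orbits with the same forward endpoint approach each other in forward time. The same holds for backward endpoints in backward time.*

The distance from a point moving along one orbit to the other orbit is convex and bounded in that direction, so it has a limit. If the limit were positive, recentering would produce two distinct parallel orbits.

**Step 2.** *If $q\in\Lambda$ and $p\in\partial M\setminus\{q\}$, then $\angle(q,p)=\pi$.*

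Move towards $q$ along an orbit that ends there. By (H2), the angle between $q$ and $p$ converges to $\angle(q,p)>0$. Recentering gives an orbit that makes this constant angle with the direction to a fixed ideal point. If the angle were less than $\pi$, then (H3) would give a nonzero normal parallel Jacobi field along that orbit. This contradicts Lemma 6(b).

We will use Step 2 through the following consequence of (H2) and the continuity of angles at a fixed point. Suppose that a ray $c$ ends at $q$, that $\angle(q,p)=\pi$, and that $p_j\to p$ and $t_j\to\infty$. Then
$$\angle_{c(t_j)}(q,p_j)\to\pi. \tag{14}$$

**Step 3.** *Fix $x\in M$, and put $q=x^-$ and $\Sigma=\{z^+:z^-=q\}$. Then $\Sigma\cup\{q\}$ is closed.*

Let $\gamma_j$ be orbits from $q$ to $p_j$, where $p_j\to p\ne q$. If $d(x,\gamma_j)$ has a bounded subsequence, a limit orbit joins $q$ to $p$, and $p\in\Sigma$.

Otherwise, Step 1 gives times $t_j\to\infty$ with $d(\Phi_{-t_j}x,\gamma_j)=1$. Recentering at $\Phi_{-t_j}x$ gives two distinct orbits with the same backward endpoint. By (14) they also have the same forward endpoint. So they are parallel, a contradiction.

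**Step 4.** *$\Lambda$ is closed.*

By Lemma 7, the set $\{y:y^+=q\}$ is empty or a closed $C^1$ submanifold of codimension $n\ge2$. Its complement $\Omega$ is therefore connected.

The set $\{y\in\Omega:y^+\in\Sigma\}$ contains $x$, and it is closed in $\Omega$ by Step 3. It is also open. Indeed, if $z^-=q$ and $z^+=y^+$, then by Step 1 we can move $y$ and $z$ along their orbits until $d(y,z)\le d_0$, and apply Lemma 8 with $z_j=z$. So this set is all of $\Omega$.

Thus all forward endpoints lie in the closed subset $\Sigma\cup\{q\}$ of $\Lambda$. By time reversal, all backward endpoints also lie in a closed subset of $\Lambda$. Hence $\Lambda$ is closed.

**Step 5: the contradiction.** By Lemma 7, $\Lambda$ is covered by countably many topologically embedded compact $n$-discs. Each is nowhere dense in $\partial M\cong S^{2n}$, by invariance of domain. By Baire's theorem there is a point $\zeta\in\partial M\setminus\Lambda$.

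Let $c$ be a ray ending at $\zeta$, and put $x_j=c(j)$. By Step 4, after passing to a subsequence, $x_j^\pm\to p_\pm\in\Lambda$. By Step 2, $\angle(\zeta,p_\pm)=\pi$. So by (14), both angles $\angle_{x_j}(\zeta,x_j^+)$ and $\angle_{x_j}(\zeta,x_j^-)$ tend to $\pi$. But their sum is $\pi$, because the directions from $x_j$ to $x_j^\pm$ are $\pm\xi$.

This contradiction proves Theorem B. Together with §3, it proves Theorem A. $\blacksquare$
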